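# Torsion-free groups that do not act on manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented torsion-free group all of whose actions by homeomorphisms on compact or contractible manifolds are trivial. This answers a question of Fisher and Silberman. For each such manifold $M$ we also find a Bieberbach group that does not embed in $\mathrm{Homeo}(M)$, and torsion-free finite-index subgroups of $\mathrm{SL}_N(\mathbb Z)$ whose actions on $M$ all have finite image. The main tool is a version, valid in every dimension, of Le Roux's index of a homeomorphism relative to a symmetry.

## 1. Introduction

### The problem

Fisher and Silberman [FS, §4.2] asked whether there are finitely generated, or even finitely presented, torsion-free groups with no nontrivial action on a compact manifold.

For actions by homeomorphisms, much weaker questions were open. Le Roux [LR2] asked for a finitely generated torsion-free group with no faithful action on the plane. Mann and Rosendal [MR] record the problem of finding one that does not embed in $\mathrm{Homeo}_0(M)$, for any single manifold $M$ of dimension at least two. Koberda and Lodha [KL] note that in these dimensions no obstruction is known for any countable torsion-free group.

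### Previous results

- **With torsion.** Mann and Su [MS] bound the rank of an elementary abelian $p$-group acting faithfully on a given compact manifold. This gives finitely presented groups, with torsion, that act trivially on all compact manifolds [FS, §4.1]. Rigidity theorems for $C^0$ actions of $\mathrm{SL}_N(\mathbb Z)$, such as [BV], also depend on torsion. As noted in [BGV, §6], those methods say nothing about torsion-free lattices.
- **With smoothness.** Fisher and Silberman [FS] found finitely presented torsion-free groups with no nontrivial smooth volume-preserving action on a compact manifold. Brown, Fisher and Hurtado [BFH] proved that $C^2$ actions of finite-index subgroups of $\mathrm{SL}_N(\mathbb Z)$ on closed manifolds of dimension at most $N-2$ have finite image.
- **In dimension one.** Orderability gives obstructions, as in Witte's theorem [W] on finite-index subgroups of $\mathrm{SL}_N(\mathbb Z)$. Hyde [H] showed that the group of boundary-fixing homeomorphisms of the disc is not left-orderable.
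- **For special kinds of action.** Le Roux [LR2] found torsion-free groups with no *free* orientation-preserving action on the plane. Koberda and Lodha [KL] proved that a generic countable torsion-free group has no nontrivial *locally moving* action.

### New results

Manifolds are topological, Hausdorff and second countable, and may have boundary. All actions are by homeomorphisms. Put $b(M)=\sum_i\dim H_i(M;\mathbb F_2)$, and call $M$ *homologically finite* if $b(M)<\infty$. Compact manifolds, their interiors, and contractible manifolds are homologically finite.

A *Bieberbach group* is the fundamental group of a closed flat manifold. It is finitely presented, torsion-free and virtually abelian.

For a nonempty $I\subset\{1,\dots,m\}$, the *diagonal subgroup* $\Delta_I\cong G$ of $G^m$ consists of the tuples that are constant on $I$ and trivial outside $I$.

**Theorem A.** *For every $n\ge1$ there is an explicit metabelian Bieberbach group $G_n$ with the following property. For every $b$ there is an $m=m(n,b)$ such that, if $\dim M\le n$ and $b(M)\le b$, then every homomorphism $G_n^{\,m}\to\mathrm{Homeo}(M)$ is trivial on some diagonal subgroup. In particular, the Bieberbach group $G_n^{\,m}$ does not act faithfully on $M$.*

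**Theorem B.**

1. *There is a nontrivial finitely presented torsion-free group all of whose actions on homologically finite manifolds are trivial.*
2. *There is a two-generator torsion-free solvable group with no faithful action on any homologically finite manifold.*
3. *A generic countable torsion-free group, in the sense of [KL], has only trivial actions on homologically finite manifolds.*

**Theorem C.** *Let $M$ be homologically finite. For all sufficiently large $N$, there is a torsion-free finite-index subgroup $\Lambda<\mathrm{SL}_N(\mathbb Z)$ such that every homomorphism $\Lambda\to\mathrm{Homeo}(M)$ has finite image.*

Some finiteness assumption on $M$ is necessary, since every countable group acts freely on some connected surface. Theorem C concerns particular subgroups, and we make no claim about all finite-index subgroups.

### The idea

Let $h$ be a fixed-point-free homeomorphism of the plane that commutes with a translation $\tau$. In [LR1], Le Roux studies the *index of $h$ relative to $\tau$*. This is the number of turns made by the pair $(x,hx)$ as $x$ travels from a point to its $\tau$-image. He computes it as a sum of half-turns prescribed by combinatorial data. In [LR2] he observes that the number of half-turns is odd when $\tau$ conjugates $h$ to $h^{-1}$.

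This relative index is what we take from [LR1]; we do not need its Brouwer theory. Modulo 2, the count of half-turns makes sense on any manifold, as a degree-one class $w$ on the space of unordered pairs of points. On the complement of $\mathrm{Fix}(h)$, this class equals the character recording which symmetries invert $h$.

When $w$ is nilpotent in equivariant cohomology, this identity forces inclusions between fixed sets. We build $G_n$ so that these inclusions close up in a cycle, and deduce that the action is trivial. A Ramsey argument then finds a diagonal subgroup of $G_n^{\,m}$ on which the required cohomological conditions hold.

The use of pairs of distinct points goes back to van Kampen and Wu. The use of equivariant cohomology to study fixed sets goes back to Borel.

## 2. Conventions

Cohomology is sheaf cohomology with $\mathbb F_2$ coefficients. On manifolds it agrees with singular cohomology. For a locally compact space $X$, the compactly supported cohomology $H_c^*(X)$ is the reduced Čech cohomology of the one-point compactification, so it carries Steenrod squares.

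Every group $\Pi$ for which we form a Borel construction has a closed smooth manifold $B\Pi=E\Pi/\Pi$ as classifying space. For a $\Pi$-space $Y$, put
$$Y_\Pi=(E\Pi\times Y)/\Pi .$$
This is a bundle over $B\Pi$ with fibre $Y$. We use the same letter for a class in $H^*(\Pi)$ and its pullback to $Y_\Pi$, and we identify $H^1(\Pi)$ with $\mathrm{Hom}(\Pi,\mathbb Z/2)$.

A homomorphism $Q\to\Pi$ between such groups induces a proper bundle map $Y_Q\to Y_\Pi$. It therefore induces maps on $H^*$, on $H_c^*$, and on the corresponding Leray–Serre spectral sequences.

In Sections 3–6, we fix $n\geq1$ and put
$$d=2n+1,\qquad D=d^3+d+1 .$$

## 3. The groups

### Chains

A *chain* of length $k$ in a group is a sequence $(g_1,\dots,g_k)$ such that
$$g_ig_{i+1}g_i^{-1}=g_{i+1}^{-1},\qquad g_ig_j=g_jg_i\quad\text{if }|i-j|\ge2 .$$
Let $Q_k$ be the group with generators $q_1,\dots,q_k$ and these defining relations. A chain of length $k$ is the same thing as a homomorphism from $Q_k$. Define $\chi_i\in H^1(Q_k)$ by $\chi_i(q_j)=\delta_{ij}$.

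We have $Q_k=\langle q_k\rangle\rtimes Q_{k-1}$. Thus $BQ_k$ is a circle bundle over $BQ_{k-1}$, and
$$\ker\chi_k=\langle q_1,\dots,q_{k-1},q_k^2\rangle .$$
The spaces $BQ_k$ are real Bott manifolds, and the following computation is standard.

**Lemma 1.** *$\chi_k^{\,k}\ne0$ in $H^*(Q_k)$.*

*Proof.* The class $\chi_k$ is nonzero on the circle fibre. By Leray–Hirsch and induction, $\chi_1\cdots\chi_k\neq0$.

For $2\le i\le k$, map $Q_k$ to $\mathbb Z/2*\mathbb Z/2=\langle s\rangle*\langle s'\rangle$ by $q_{i-1}\mapsto s$ and $q_i\mapsto ss'$, sending the other generators to $1$. The degree-one classes dual to $s$ and $s'$ have product zero, because the classifying space of a free product is a wedge. They pull back to $\chi_{i-1}+\chi_i$ and $\chi_i$. Hence $\chi_i^2=\chi_i\chi_{i-1}$, and
$$\chi_k^{\,k}=\chi_k\chi_{k-1}^{\,k-1}=\dots=\chi_k\chi_{k-1}\cdots\chi_1\ne0. \qquad\square$$

### The group $G=G_n$

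Form a directed graph on $\{1,\dots,D\}$ with arrows
$$i\to i+1\quad(1\le i<D),\qquad D\to j\quad(1\le j\le d).$$
Let $t_0,t_1,\dots,t_D$ be coordinates on $\mathbb R^{D+1}$. For $1\le i\le D$, define an isometry $a_i$ by the following rules.

- It sends $t_i$ to $t_i+1$.
- It sends $t_j$ to $-t_j$ whenever $i\to j$.
- If $i=d+1$, it sends $t_0$ to $-t_0$. If $i=D$, it sends $t_0$ to $1-t_0$.
- It leaves all other coordinates unchanged.

Let $G=G_n=\langle a_1,\dots,a_D\rangle$.

A check in each coordinate shows that $a_ia_ja_i^{-1}=a_j^{-1}$ if $i\to j$. It also shows that $a_i$ and $a_j$ commute if no arrow joins $i$ and $j$, unless $\{i,j\}=\{d+1,D\}$. Consequently:

- **(G1)** For $1\le i\le D-d$, the sequence $(a_i,\dots,a_{i+d})$ is a chain.
- **(G2)** The sequence $(a_{d+2},\dots,a_D)$ is a chain of length $d^3$.
- **(G3)** For $1\le j\le d$, the elements $a_{d+2},\dots,a_{D-1}$ commute with $a_j$, and $a_Da_ja_D^{-1}=a_j^{-1}$.

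For (G1), note that the only such sequence containing $a_D$ starts at the index $D-d>d+1$.

The purpose of the coordinate $t_0$ is to exclude torsion, much as in the Hantzsche–Wendt group.

**Lemma 2.** *Every $g\in G$ either acts on some coordinate as translation by an odd integer, or is a translation by a vector in $2\mathbb Z^{D+1}$. The group $G$ is a metabelian Bieberbach group.*

*Proof.* The element $g$ acts by $t_j\mapsto(-1)^{s_j}t_j+c_j$, with $s_j\in\mathbb Z/2$ and $c_j\in\mathbb Z$. Put $\varepsilon_j=c_j\bmod 2$. Both $s_j$ and $\varepsilon_j$ are homomorphisms $G\to\mathbb Z/2$. Evaluating them on the generators gives
$$s_j=\sum_{i\to j}\varepsilon_i\quad(j\ge1),\qquad s_0=\varepsilon_{d+1}+\varepsilon_D,\qquad\varepsilon_0=\varepsilon_D .$$

Suppose that $g$ acts on no coordinate as an odd translation. Then, for every $j$,
$$\varepsilon_j=1\ \Longrightarrow\ s_j=1. \tag{1}$$

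Assume that $\varepsilon_D=1$. Since $s_j=\varepsilon_{j-1}$ for $j\ge d+2$, repeated use of (1) gives $\varepsilon_{d+1}=1$. Then $\varepsilon_0=1$ and $s_0=0$, contradicting (1).

So $\varepsilon_D=0$. Now $s_1=0$, and $s_j=\varepsilon_{j-1}$ for all $j\ge2$. By (1) and induction, $\varepsilon_1=\dots=\varepsilon_D=0$. Hence all the $s_j$ and $\varepsilon_j$ vanish. This proves the first assertion, which implies that $G$ is torsion-free.

The group $G$ is discrete. It is metabelian because its linear parts are diagonal. It is cocompact because the translations $a_1^2,\dots,a_D^2$ and $(a_Da_{d+1})^2$ are linearly independent. $\square$

## 4. The relative index

In Sections 4 and 5, $M$ is a connected manifold without boundary, of dimension $r$ with $1\le r\le n$, on which $G$ acts.

Let $\widetilde P=\{(x,y)\in M\times M:x\ne y\}$. Let $\sigma$ be the involution exchanging the two coordinates, and put $P=\widetilde P/\sigma$. The diagonal action of $G$ commutes with $\sigma$. Let
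$$w\in H^1(P_G)$$
be the class of the double cover $\widetilde P_G\to P_G$. When $M=\mathbb R^2$, the restriction of $w$ to $P$ counts the half-turns of a pair of points modulo 2.

**Definition.** The action is *untwisted* if:

- **(U1)** $w^d=0$ in $H^*(P_G)$.
- **(U2)** There is a class $\mu\in H_c^r(M_G)$ that restricts to the generator of $H_c^r(M)$ and satisfies $\mathrm{Sq}^i\mu=0$ for all $i>0$.

Both conditions hold for the trivial action, since $d>\dim P$. We will show that the trivial action is the only untwisted one. For the rest of this section, assume (U1).

**Lemma 3.** *Let $Q=Q_k$, let $\rho:Q\to G$ be a homomorphism, and let $\chi:Q\to\mathbb Z/2$ be a surjective homomorphism. Let $Y$ be a manifold with a $Q$-action. Suppose that a continuous map $F:Y\to\widetilde P$ satisfies*
$$F(qy)=\sigma^{\chi(q)}\rho(q)F(y)\qquad(q\in Q,\ y\in Y).$$
*Then $\chi^d=0$ in $H^*(Y_Q)$.*

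*Proof.* Choose a $\rho$-equivariant map $EQ\to EG$. Its product with $F$ induces a map $f:Y_Q\to P_G$. It also induces a map of double covers
$$(EQ\times Y)/\ker\chi\longrightarrow\widetilde P_G$$
that covers $f$ and commutes with the deck involutions. So $f^*w=\chi$, and (U1) gives the result. $\square$

The next lemma is the form of the relative index that we need.

**Lemma 4.** *Let $Q=Q_k$ act on $M$ through a homomorphism $\varphi:Q\to G$. Let $\chi:Q\to\mathbb Z/2$ be a surjective homomorphism, and let $h\in G$. Suppose that $\varphi(q)h\varphi(q)^{-1}$ equals $h$ when $\chi(q)=0$, and equals $h^{-1}$ when $\chi(q)=1$. Then $Y=M\setminus\mathrm{Fix}(h)$ is $Q$-invariant, and $\chi^d=0$ in $H^*(Y_Q)$.*

*Proof.* The set $Y$ is invariant because $\mathrm{Fix}(h)=\mathrm{Fix}(h^{-1})$. Define
$$F(y)=(y,hy),\qquad
\rho(q)=\begin{cases}\varphi(q)&\text{if }\chi(q)=0,\\ h\varphi(q)&\text{if }\chi(q)=1.\end{cases}$$
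The conjugation relations show that $\rho$ is a homomorphism.

If $\chi(q)=0$, then $\rho(q)F(y)=F(qy)$. If $\chi(q)=1$, then $h\varphi(q)h=\varphi(q)$, so
$$\rho(q)F(y)=\big(h\varphi(q)y,\ \varphi(q)y\big)=\sigma F(qy).$$
Now apply Lemma 3. $\square$

Lemma 3 also shows that fixed points propagate along chains. We write $\mathrm{Fix}(g_1,\dots,g_k)$ for the set of common fixed points.

**Lemma 5.**

*(a) If $(g_1,\dots,g_d)$ is a chain in $G$, then $\mathrm{Fix}(g_1,\dots,g_{d-1},g_d^2)\subset\mathrm{Fix}(g_d)$.*

*(b) If $(g_1,\dots,g_{d+1})$ is a chain in $G$, then $\mathrm{Fix}(g_1,\dots,g_d)\subset\mathrm{Fix}(g_{d+1})$.*

*Proof.* (a) Let $\rho:Q_d\to G$ be the homomorphism given by the chain. Suppose that $x$ is fixed by $g_1,\dots,g_{d-1},g_d^2$ and that $g_dx\ne x$. The normal subgroup $\ker\chi_d$ fixes both $x$ and $g_dx$, and the other elements of $Q_d$ exchange them.

Apply Lemma 3 with $Y$ a point and $F(Y)=(x,g_dx)$. It gives $\chi_d^{\,d}=0$ in $H^*(Q_d)$, contradicting Lemma 1.

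(b) Let $x\in\mathrm{Fix}(g_1,\dots,g_d)$ and write $h=g_{d+1}$. The elements $g_1,\dots,g_{d-1},g_d^2$ commute with $h$, so they fix $hx$. By (a), $g_d$ also fixes $hx$. Therefore
$$hx=g_dhx=h^{-1}g_dx=h^{-1}x .$$
Thus $x\in\mathrm{Fix}(g_2,\dots,g_d,h^2)$. Applying (a) to the chain $(g_2,\dots,g_d,h)$ gives $hx=x$. $\square$

## 5. Untwisted actions are trivial

Lemma 4 produces classes that vanish on the complement of a fixed set. Condition (U2) restricts which classes can do so. Let $e$ be the power of 2 with $n<e\le2n$.

**Lemma 6.** *Assume (U2). Let $Q=Q_k$ act on $M$ through a homomorphism to $G$. Let $X\subsetneq M$ be a closed set fixed pointwise by $Q$, and put $U=M\setminus X$. If $\alpha\in H^*(Q)$ vanishes in $H^*(U_Q)$, then $\alpha^e=0$ in $H^*(Q)$.*

*Proof.* Pull $\mu$ back to $H_c^r(M_Q)$. It retains both properties in (U2).

*Step 1: restrict $\mu$ to $X_Q$.* Since $U$ is nonempty and $M$ is connected, the map $H_c^r(U)\to H_c^r(M)$ is onto. The exact sequence
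$$H_c^j(U)\to H_c^j(M)\to H_c^j(X)\to H_c^{j+1}(U)$$
then gives $H_c^j(X)=0$ for $j\ge r$.

We have $X_Q=BQ\times X$. By the Künneth formula we may write
$$\mu|_{X_Q}=\sum_i v_i\otimes\xi_i .$$
Here the sum is finite, the $\xi_i\in H_c^*(X)$ are homogeneous and linearly independent, and each $v_i\in H^*(Q)$ is homogeneous of degree between $1$ and $r$. Let $V$ be the linear span of the $v_i$, and let $J\subset H^*(Q)$ be the ideal generated by $V$.

*Step 2: every element of $J$ has zero $e$-th power.* The total Steenrod square $\mathrm{Sq}$ fixes $\mu$. By the Cartan formula,
$$\sum_i\mathrm{Sq}(v_i)\otimes\mathrm{Sq}(\xi_i)=\sum_iv_i\otimes\xi_i .$$
The operator $\mathrm{Sq}$ is injective, since it is the identity plus terms that raise degree. So the classes $\mathrm{Sq}(\xi_i)$ are linearly independent. Applying functionals dual to them in the second factor shows that $\mathrm{Sq}(v_i)\in V$ for every $i$.

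The subspace $V$ is graded, so it is invariant under each $\mathrm{Sq}^j$. In particular, it contains the square of each of its homogeneous elements. Hence $v_i^e\in V$. But $v_i^e$ has degree at least $e>r$, so $v_i^e=0$. Taking $e$-th powers is a ring homomorphism in characteristic 2, and the claim follows.

*Step 3: $\alpha\in J$.* Let $\gamma\in H^*(Q)$ be orthogonal to $J$ for the Poincaré pairing of the closed manifold $BQ$. Since $J$ is an ideal and the pairing is nondegenerate, $\gamma J=0$.

Thus $\gamma\mu$ restricts to zero on $X_Q$, so it is the extension by zero of a class $\eta\in H_c^*(U_Q)$. Then $\alpha\gamma\mu$ is the extension by zero of $\alpha\eta$. Since $\alpha$ vanishes on $U_Q$, we get $\alpha\gamma\mu=0$.

The map $\beta\mapsto\beta\mu$ from $H^*(Q)$ to $H_c^{*+r}(M_Q)$ is injective, because integration along the fibre is a left inverse. Therefore $\alpha\gamma=0$. This holds for every $\gamma\in J^\perp$, so $\alpha\in(J^\perp)^\perp=J$.

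Steps 2 and 3 give $\alpha^e=0$. $\square$

**Proposition 7.** *Every untwisted action of $G$ on $M$ is trivial.*

*Proof.* Let $X=\mathrm{Fix}(a_1,\dots,a_d)$. By (G1) and Lemma 5(b), the points of $X$ are fixed successively by $a_{d+1},a_{d+2},\dots,a_D$. So $X=\mathrm{Fix}(G)$.

Suppose that $X\ne M$. Put $U=M\setminus X$ and $U_j=M\setminus\mathrm{Fix}(a_j)$, so that
$$U=U_1\cup\dots\cup U_d .$$
Let $k=d^3$. Let $Q=Q_k$ act through the chain (G2), and put $\chi=\chi_k$. By (G3) and Lemma 4, for $1\le j\le d$ the set $U_j$ is $Q$-invariant and $\chi^d$ vanishes on $(U_j)_Q$.

So $\chi^d$ lifts to $H^*(U_Q,(U_j)_Q)$ for each such $j$. The product of these $d$ lifts lies in $H^*(U_Q,U_Q)=0$. Hence $\chi^{d^2}$ vanishes on $U_Q$.

Lemma 6 now gives $\chi^{d^2e}=0$ in $H^*(Q_k)$. Since $d^2e<d^3=k$, this contradicts Lemma 1. $\square$

## 6. Untwisting, and the proof of Theorem A

Let $I_1,\dots,I_\ell$ be disjoint nonempty subsets of $\{1,\dots,m\}$. We call
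$$\Delta_{I_1}\times\dots\times\Delta_{I_\ell}\cong G^\ell$$
a *block subgroup* of $G^m$ of rank $\ell$. A block subgroup of a block subgroup is a block subgroup. The block subgroups of rank one are the diagonal subgroups.

**Lemma 8.** *Given $\ell,c,p\ge1$, the following hold for all sufficiently large $m$.*

*(a) Every homomorphism from $G^m$ to a group of order at most $c$ is trivial on some block subgroup of rank $\ell$.*

*(b) Any $c$ classes in $H^p(G^m)$ vanish simultaneously on some block subgroup of rank $\ell$.*

*Proof.* (a) Let $\Phi$ be the target group. There are at most $c^D$ homomorphisms $G\to\Phi$. If $m$ is large, then $\ell|\Phi|$ of the factors of $G^m$ map by the same homomorphism $\varphi$. Divide these factors into $\ell$ blocks of size $|\Phi|$. The diagonal of each block maps by $g\mapsto\varphi(g)^{|\Phi|}=1$.

(b) For $I\subset\{1,\dots,m\}$, let $\mathrm{pr}_I:G^m\to G^{|I|}$ be the projection, with the coordinates in increasing order. By the Künneth formula, each $\alpha\in H^p(G^m)$ has a unique expansion
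$$\alpha=\sum_{1\le|I|\le p}\mathrm{pr}_I^*\alpha_I,\qquad\alpha_I\in\big(H^{>0}(G)\big)^{\otimes|I|}.$$
Colour each $I$ by the list of the components $\alpha_I$ of the $c$ given classes. Since $H^*(G)$ is finite, the number of colours is bounded independently of $m$.

Choose a power of two $L>p$. By the finite Ramsey theorem, for large $m$ there is a set $S$ of $\ell L$ indices such that the colour of $I\subset S$ depends only on $|I|$. Divide $S$ into consecutive blocks $I_1,\dots,I_\ell$ of size $L$. Let $\iota:G^\ell\to G^m$ be the inclusion of the corresponding block subgroup.

Let $\alpha$ be one of the given classes. If $I\not\subset S$, then $\iota^*\mathrm{pr}_I^*\alpha_I=0$, because some coordinate of $\mathrm{pr}_I\circ\iota$ is trivial.

If $I\subset S$, then both $\alpha_I$ and $\mathrm{pr}_I\circ\iota$ depend only on the numbers $p_j=|I\cap I_j|$. The number of sets $I\subset S$ with given $(p_1,\dots,p_\ell)$ is $\prod_j\binom{L}{p_j}$. This number is even, because $0<p_j<L$ for some $j$. So the terms cancel and $\iota^*\alpha=0$. $\square$

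**Proposition 9.** *For every $b$ there is an $m_0=m_0(n,b)$ with the following property. Let $G^{m_0}$ act on a connected manifold $M$ without boundary, with $1\le\dim M\le n$ and $b(M)\le b$. Then the action of some diagonal subgroup is untwisted.*

*Proof.* We start from an action of $G^m$ and pass repeatedly to block subgroups using Lemma 8. The number of steps, and the values of $c$ and $p$ in each step, will be bounded in terms of $n$ and $b$. Working backwards from a final rank of one therefore determines $m_0$. At each stage we write $\Pi$ for the current block subgroup. Put $r=\dim M$.

*Step 1: trivial action on cohomology.* By Poincaré duality, $H_c^*(M)$ has total dimension at most $b$. The exact sequence for the diagonal in $M\times M$ shows that $H_c^*(\widetilde P)$ has total dimension at most $b^2+b$. By duality, so does $H^*(\widetilde P)$. The Gysin sequence
$$H^{j-1}(P)\to H^j(P)\to H^j(\widetilde P)$$
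then gives $\dim H^j(P)\le b^2+b$ for all $j$. Also $H^j(P)=0$ for $j>2n$.

By Lemma 8(a), we may therefore assume that $\Pi$ acts trivially on $H^*(P)$ and on $H_c^*(M)$. We obtain spectral sequences
$$E_2^{p,q}=H^p(\Pi)\otimes H^q(P)\ \Longrightarrow\ H^{p+q}(P_\Pi),$$
$$E_2^{p,q}=H^p(\Pi)\otimes H_c^q(M)\ \Longrightarrow\ H_c^{p+q}(M_\Pi),$$
which are natural under restriction to block subgroups. Both have the following property.

> $(*)$ Any one element of $E_s^{p,q}$, with $1\le p\le d$ and $2\le s\le\infty$, can be made zero by restriction to a block subgroup.

Indeed, such an element is represented by an element of $E_2^{p,q}$. That representative involves at most $b^2+b$ classes in $H^p(\Pi)$, and Lemma 8(b) kills them.

*Step 2: killing classes that vanish on the fibre.* Let $\zeta$ be a class of degree $j\le d$ in $H^*(P_\Pi)$ or $H_c^*(M_\Pi)$ that restricts to zero on the fibre. Then $\zeta$ has filtration at least $1$.

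Suppose that it has filtration at least $p$, where $1\le p\le j$. Apply $(*)$ to its image in $E_\infty^{p,j-p}$. After restriction, $\zeta$ has filtration at least $p+1$. After at most $j$ such restrictions, $\zeta$ is zero.

The class $w^d$ restricts to zero on $P$, because $d>2n$. So we may assume that $w^d=0$ in $H^*(P_\Pi)$.

*Step 3: constructing $\mu$.* In the second spectral sequence, let $\omega\in E_2^{0,r}=H_c^r(M)$ be the generator. If $\omega$ survives to the page $E_s$, its differential lies in $E_s^{s,r-s+1}$. By $(*)$, after a restriction $\omega$ survives to $E_{s+1}$. Doing this for $s=2,\dots,r+1$ makes $\omega$ a permanent cycle. It is then the restriction of some $\mu\in H_c^r(M_\Pi)$.

For $1\le i\le r$, the class $\mathrm{Sq}^i\mu$ has degree between $r+1$ and $2r$, so it vanishes on the fibre. By Step 2 we may assume that all these classes are zero. For $i>r$, we have $\mathrm{Sq}^i\mu=0$ automatically.

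All these properties persist under restriction. So a diagonal subgroup of the final $\Pi$ satisfies (U1) and (U2). $\square$

**Proof of Theorem A.** The interior of $M$ is invariant, dense, and homotopy equivalent to $M$. So we may assume that $M$ has no boundary. If $M$ is connected, the theorem follows from Propositions 7 and 9, the case of a point being trivial.

It follows that any action of $G^{\ell m_0}$ on such a connected manifold is trivial on a block subgroup of rank $\ell$. To see this, apply the connected case to $\ell$ disjoint sets of $m_0$ factors.

In general, $M$ has at most $b$ components. By Lemma 8(a), we may pass to a block subgroup of rank $m_0^{\,b}$ that preserves each component. Now apply the previous paragraph to the components one after another. We obtain a diagonal subgroup that acts trivially on $M$. $\square$

## 7. Proofs of Theorems B and C

Let $K$ be the direct sum, over all $n\geq 1$, of countably infinitely many copies of $G_n$. It is countable, torsion-free and metabelian. Its word problem is solvable, since its elements are finite lists of explicit integer affine maps. It contains every $G_n^{\,m}$. By Theorem A,
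$$K\text{ has no faithful action on a homologically finite manifold.}\tag{2}$$

### Proof of Theorem B(1)

Recall that HNN extensions and amalgamated products of torsion-free groups are torsion-free. We also use the following form of Higman's embedding theorem [C, Theorem 2.2]: *a torsion-free group with a countably generated recursive presentation embeds in a finitely presented torsion-free group.*

Fix $z\in K\setminus\{1\}$. For each $g\in K\setminus\{1\}$, adjoin a stable letter conjugating $g$ to $z$. The resulting group is torsion-free and recursively presented, so it embeds in a finitely presented torsion-free group $E$. By (2), every action of $E$ on a homologically finite manifold kills a nontrivial element of $K$, and hence kills $z$.

It remains to embed $E$ in a finitely presented torsion-free group that is normally generated by $z$. We use a construction of Adian–Rabin type.

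Put $E_1=E*\langle v\rangle$. Let $e_1,\dots,e_s$ be a list consisting of $v$, $z^2$, and finitely many nontrivial elements generating $E$. Form the HNN extension
$$E_2=\langle E_1,u_1,\dots,u_s\mid u_izu_i^{-1}=e_i\ \ (1\le i\le s)\rangle .$$
The elements $z_i=v^izv^{-i}$, for $1\le i\le s$, freely generate a free subgroup of $E_1$. This subgroup meets both $E$ and $\langle v\rangle$ trivially, so it meets each of $\langle z\rangle$ and $\langle e_i\rangle$ trivially. By Britton's lemma, $z_1,\dots,z_s,u_1,\dots,u_s$ freely generate a free subgroup of $E_2$.

Take a second copy $E_2'$ of $E_2$. Let $\Gamma$ be the amalgamated product of $E_2$ and $E_2'$ along these free subgroups, with the identifications
$$z_i=u_i',\qquad u_i=z_i'\qquad(1\le i\le s).$$
Then $\Gamma$ is finitely presented and torsion-free, and it contains $E$.

Consider the quotient of $\Gamma$ by the normal closure of $z$. There all the $e_i$ are trivial, and so are all the $u_i'=z_i$. Hence $e_i'=z'$ for every $i$. One of the $e_i'$ is $(z')^2$, so $z'=1$. Therefore all the $e_i'$ and all the $u_i=z_i'$ are trivial, and the quotient is trivial.

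Every action of $\Gamma$ on a homologically finite manifold kills $z$, and is therefore trivial. $\square$

### Proof of Theorem B(2)

By the Neumann–Neumann embedding [NN], a countable group $K$ embeds in a two-generator subgroup of the unrestricted wreath product $(K\,\mathrm{Wr}\,\mathbb Z)\,\mathrm{Wr}\,\mathbb Z$. For our $K$, this wreath product is torsion-free and solvable of derived length at most 4. Now apply (2). $\square$

If the dimension is bounded, there is a simpler example. The restricted wreath product $G_n\wr\mathbb Z$ is finitely generated and torsion-free, and it contains every $G_n^{\,m}$. So it has no faithful action on a homologically finite manifold of dimension at most $n$.

### Proof of Theorem B(3)

A generic countable torsion-free group is simple, and it contains every finitely generated torsion-free group with solvable word problem. This is due to Goldbring, Kunnawalkam Elayavalli and Lodha; see [KL, Theorem 4.1]. Such a group contains every $G_n^{\,m}$. By Theorem A, any action on a homologically finite manifold has nontrivial kernel. By simplicity, the action is trivial. $\square$

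### Proof of Theorem C

Choose $n$ and $m$ so that Theorem A applies to $M$, and put $\Pi=G_n^{\,m}$. This group acts faithfully on $\mathbb R^R$, where $R=m(D+1)$, by integer affine maps with diagonal linear part. Write these maps as upper triangular matrices of size $R+1$. Append a diagonal entry equal to the determinant, and then an identity block. This embeds $\Pi$ in $\mathrm{SL}_N(\mathbb Z)$ for every $N\ge R+2$.

Let $\Gamma(4)<\mathrm{SL}_N(\mathbb Z)$ be the principal congruence subgroup of level 4. It is torsion-free by Minkowski's lemma. Put
$$\Lambda=\Pi\cdot\Gamma(4).$$
This is a subgroup of finite index.

We claim that $\Lambda$ is torsion-free. Suppose that $\lambda\in\Lambda$ has prime order, and choose $g\in\Pi$ with $\lambda\equiv g\pmod4$. Since $\Gamma(4)$ is torsion-free, $\lambda$ has the same order as $g$ modulo 4. The element $g^2$ is a translation by a vector with even entries, so $g^4\equiv I\pmod4$. Hence $\lambda$ has order 2, and $g^2\equiv I\pmod4$.

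It follows that $g$ acts on no coordinate as an odd translation. By Lemma 2, applied in each factor, $g$ is a translation by a vector with even entries. So $\lambda=I+2A$, where $A$ is an integer matrix that is strictly upper triangular modulo 2. The equation $\lambda^2=I$ gives $A^2=-A$. Thus $A$ is both nilpotent and idempotent modulo 2, so $A\equiv0\pmod2$. Then $\lambda\in\Gamma(4)$, a contradiction.

Finally, consider any action of $\Lambda$ on $M$. By Theorem A, its kernel contains a copy of $G_n$, so the kernel is infinite. Margulis's normal subgroup theorem [M] states that a normal subgroup of a lattice in $\mathrm{SL}_N(\mathbb R)$, $N\ge3$, is finite or has finite index. So the action has finite image. $\square$
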